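\documentclass{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\numberwithin{equation}{section}
\swapnumbers

\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[equation]{Definition}
\newtheorem{Cons}[equation]{Construction}
\theoremstyle{remark}
\newtheorem{Rem}[equation]{Remark}
\newtheorem{Not}[equation]{Notation}

\newcommand{\nc}{\newcommand}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Sq}{Sq}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\rmH}{H}
\DeclareMathOperator{\Nm}{N}
\nc{\bbF}{\mathbb{F}}
\nc{\bbQ}{\mathbb{Q}}
\nc{\bbR}{\mathbb{R}}
\nc{\bbS}{\mathbb{S}}
\nc{\bbZ}{\mathbb{Z}}
\nc{\gm}{\mathfrak{m}}
\nc{\cO}{\mathcal{O}}
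\nc{\eps}{\epsilon}
\nc{\MU}{\mathrm{MU}}

\begin{document}

\title[Free $A_4$-actions and the Lubin--Tate disc]{Free actions of $A_4$ on a product of two spheres and \\ equivariant line bundles on the Lubin--Tate disc}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that if $A_4$ acts freely on a product of two spheres, then their dimensions are either logarithmically close or exponentially far apart. The exponential rate is sharp and is that of the Radon--Hurwitz numbers.
\end{abstract}

\maketitle

\section{Introduction}

Let $A_4=V\rtimes C_3$ be the alternating group on four letters, with $V\simeq(\bbZ/2)^2$. For an integer $l\geq1$, write $\ord(l)$ for the exponent of~$2$ in~$l$. If $\ord(l)=4\alpha+\beta$ with $0\le\beta\le3$, the \emph{Radon--Hurwitz number} of~$l$ is $\rho(l)=8\alpha+2^\beta$. It lies between $2\ord(l)$ and $2\ord(l)+2$. Logarithms are to base~$2$.

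\medbreak

By Swan~\cite{Swan60}, the dimensions in which a finite group acts freely on a homotopy sphere are governed by its cohomological period. For products of two spheres there are broad existence theorems, due to Adem--Smith~\cite{AdemSmith01} and Jackson~\cite{Jackson07}, but the possible dimensions are poorly understood. The basic case is~$A_4$, which is contained in every simple group of rank two. Oliver~\cite{Oliver79} proved that it cannot act freely on $S^n\times S^n$, and B\l aszczyk asked on which $S^n\times S^m$ it can; see~\cite[\S\,1]{RSY}.

The strongest published answer is due to R\"uping, Stephan and Yal\c c\i n~\cite{RSY}. The two $k$-invariants of a free action generate an ideal of $\rmH^*(A_4,\bbF_2)$ that is closed under Steenrod operations, and they classify the ideals that can arise in this way. There is a \emph{fibered} family, for which
\[
\{n,m\}=\{3k-1,\ 2l-1\}\qquad\textrm{with}\qquad k\le2^{\ord(l)},
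\]
and a \emph{mixed} family, for which $m/n$ is bounded (Theorem~\ref{thm:RSY}). They leave open whether all fibered ideals come from actions, and they ask whether the mixed ones do~\cite[Question~1.5]{RSY}.

We show that most ideals in either family come from no action, and we determine the true order of the bound on~$k$ (see Theorems~\ref{thm:main} and~\ref{thm:exist}):

\begin{Thm}
\label{thm:intro}%
There is a constant $C$, and for every $\eps>0$ a constant~$C_\eps$, with the following property. If $A_4$ acts freely on a finite CW-complex with the integral cohomology ring of $S^n\times S^m$, where $1\le n<m$, then
\begin{enumerate}[\rm(a)]
\item
$m-n\le C\log m$, \ or
\item
$n=3k-1$ and $m=2l-1$, with $k\le(2+\eps)\ord(l)+C_\eps$.
\end{enumerate}
Conversely, if $k\le\rho(l)$ and $k\neq l$, then $\SO(3)$, and hence~$A_4$, acts freely and smoothly on $S^{3k-1}\times S^{2l-1}$.
\end{Thm}

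For instance, let $n\equiv2\pmod 3$ be large and look for the least $m\geq2n$ such that $A_4$ acts freely on $S^n\times S^m$. Steenrod operations permit $m=O(n)$. The actual value is
\[
m=2^{\,n/6+o(n)}
\]
by Corollary~\ref{cor:rate}. The same formula holds for $S_4$ and~$A_5$, and the lower bound holds for every finite group containing~$A_4$.

Theorem~\ref{thm:intro} does not give the exact list of dimensions. We do not decide the pairs in~(a), although only $O(\log^3N)$ of them with $m\le N$ remain possible (Remark~\ref{rem:window}). In particular, we do not prove that no mixed ideal at all is realizable. Nor do we close the gap between $\rho(l)$ and $(2+o(1))\ord(l)$, and our constants are not computed.

The method resembles Balmer's comparison of endotrivial modules with equivariant line bundles on the Brown complex~\cite{Balmer15}. There, a modular invariant is carried to characteristic zero along roots of unity. It reappears as the ratio between a local trivialization of a line bundle and its translates. A power of that trivialization then descends to the orbit space, which is contractible by Symonds~\cite{Symonds98}, and this forces the ratio to be trivial. We use no theorem from~\cite{Balmer15}, but our argument has three analogous steps. Roots of unity correspond to the points of order two on a formal group of height two, which generate a ring~$A$ of characteristic zero with commuting actions of $\GL_2(\bbF_2)$ and of the Morava stabilizer group~$\bbS$. The object we carry across is the following.

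\begin{Def}
\label{def:pair}%
An \emph{invariant pair} consists of two elements $\lambda_1,\lambda_2$ in the maximal ideal of~$A$ such that
\begin{enumerate}[(\textrm{IP}\,1)]
\item
the ideal $(\lambda_1,\lambda_2)$ is stable under $\bbS$ and under $C_3\le\GL_2(\bbF_2)$;
\item
the leading forms of $\lambda_1$ and $\lambda_2$ are coprime and $C_3$-invariant.
\end{enumerate}
\end{Def}

In Section~\ref{sec:pairs} we lift the $k$-invariants of a free action to an invariant pair. Where one generator is much larger than the other, it trivializes a line bundle which is $\bbS$-equivariant up to a small error. Its norm descends to the orbit space under $\GL_2(\bbF_2)$, and that orbit space is a $2$-adic disc. On the disc, the number of zeros of such a function must be divisible by a high power of~$2$ (Proposition~\ref{prop:disc}). This divisibility yields Theorem~\ref{thm:intro}.

Some other precedents should be named. The divisibility resembles the classical condition for an ideal $(p^i,v_1^j)$ of $BP_*$ to be invariant; see~\cite{MRW77}. Height two cohomology of~$BV$ was applied to nonimmersion problems by Davis~\cite{Davis84}. Vector fields on the Lubin--Tate disc arising from~$\bbS$ were studied by Gross and Hopkins~\cite{GrossHopkins94}. Finally, some fibered ideals were already realized in~\cite{RSY}, by the methods of~\cite{ADU04} and~\cite{AdemSmith01}.

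\section{The Lubin--Tate disc and zeros of functions}
\label{sec:disc}%

This section contains no topology. We set up the rings involved and prove the divisibility statement.

\begin{Not}
\label{not:LT}%
Let $W$ be the ring of Witt vectors of~$\bar\bbF_2$, and extend $\ord$ to~$W$. Fix a formal group law $F_0$ of height two over~$\bar\bbF_2$. By Lubin--Tate~\cite{LubinTate66}, it has a universal deformation~$F$ over $E_0=W[[z]]$. We choose the parameter~$z$ so that
\[
[2]_F(T)=2T+zT^2+c_3T^3+c_4T^4+\cdots
\]
with $c_3\in(2,z)$ and $c_4$ a unit. The group $\bbS=\Aut(F_0)$ is the unit group of the maximal order in the quaternion division algebra over~$\bbQ_2$, so none of its open subgroups is abelian. It acts continuously and $W$-linearly on~$E_0$. Each $\sigma\in\bbS$ lifts to an isomorphism between $F$ and~$\sigma^*F$.
\end{Not}

\begin{Not}
\label{not:A}%
Let $A$ be the $E_0$-algebra classifying level-two structures on~$F$. We use the following facts, due to Drinfeld~\cite[\S\,4]{Drinfeld74}.
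\begin{itemize}
\item
$A$ is a regular local ring of dimension two, finite and free of rank six over~$E_0$.
\item
Its maximal ideal is $\gm=(x,y)$, where $x$, $y$ and $x+_Fy$ are the three roots of the Weierstrass polynomial of $[2]_F(T)/T$.
\item
The extension of fraction fields is Galois with group $\GL_2(\bbF_2)$, which permutes these three roots. The action of~$\bbS$ extends to~$A$ and commutes with it.
\end{itemize}
An element $\lambda\in\gm^d\smallsetminus\gm^{d+1}$ has a \emph{leading form}, which is a homogeneous polynomial of degree~$d$ in $\bar\bbF_2[x,y]$. We put
\[
\hat L=xy(x+_Fy)\in A,\qquad L=xy(x+y),\qquad Q=x^2+xy+y^2 .
\]
Thus $L$ is the leading form of~$\hat L$. Every non-zero $C_3$-invariant form can be written $L^ah'$ with $h'$ coprime to~$L$. The \emph{norm} of $\lambda\in A$ is
\[
\Nm\lambda=\prod_{\gamma\in\GL_2(\bbF_2)}\gamma\lambda\ \in E_0 .
\]
\end{Not}

\begin{Not}
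\label{not:gauss}%
For real $t>0$, let $\nu_t$ be the Gauss valuation on~$E_0$:
\[
\nu_t\Big(\sum a_iz^i\Big)=\min_i\big(\ord(a_i)+it\big).
\]
Let $\Theta\in E_0$ be non-zero. When $t$ is irrational, the minimum for~$\Theta$ is attained at a single index, which we denote by~$b_t(\Theta)$. It is the number of zeros of~$\Theta$ in the disc $\ord(z)\geq t$. The function $t\mapsto\nu_t(\Theta)$ is non-negative, concave and piecewise linear, with slope~$b_t(\Theta)$. Hence $b_t(\Theta)$ is non-increasing in~$t$, and
\begin{equation}
\label{eq:slope}%
0\le b_t(\Theta)\le\nu_t(\Theta)/t .
\end{equation}
\end{Not}

\begin{Lem}
\label{lem:ends}%
Let $0<t<2/3$ be irrational. Then $\nu_t$ has exactly three extensions $w$ to the fraction field of~$A$, and $C_3$ permutes them transitively. Let $\lambda\in A$ have leading form~$h$, of degree~$d$. Then:
\begin{enumerate}[\rm(a)]
\item
$\nu_t(\Nm\lambda)=2\sum_w w(\lambda)$.
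\item
$w(\lambda)\geq dt/2$ for each~$w$, with equality if $h$ is coprime to~$L$.
\item
If $h=L^ah'$ with $h'$ coprime to~$L$ and of degree~$d'$, then $w(\lambda)=a+d't/2$ for each~$w$, provided $t$ is close enough to~$2/3$.
\end{enumerate}
\end{Lem}

\begin{proof}
The Newton polygon of $[2]_F(T)$ has vertices $(1,1)$, $(2,t)$ and $(4,0)$. So under any extension~$w$, one of the three roots has valuation $1-t$ and the other two have valuation $t/2<1-t$. As $t/2\notin\bbZ+\bbZ t$, every extension has ramification index at least two, and there are at most three extensions. The group~$C_3$ permutes the roots cyclically, so it moves a given~$w$ to three distinct extensions. This proves the first claim and~(a).

The inequality in~(b) holds because $w\geq0$ on~$A$ and $w\geq t/2$ on the generators of~$\gm$. Let $x'$ be the root of valuation $1-t$ and let $y'$ be another root, so that $\gm=(x',y')$. If $h$ is coprime to~$L$, then
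\[
\lambda\in c\,y'^{\,d}+x'\gm^{d-1}+\gm^{d+1}
\]
for some unit~$c$. This gives the equality. (For $d=0$, the element $\lambda$ is itself a unit.)

For~(c), choose $\lambda'\in A$ with leading form~$h'$. Since $w(\hat L)=1$, we have $w(\hat L^a\lambda')=a+d't/2$, which tends to $d/3$ as $t\to2/3$. The difference $\lambda-\hat L^a\lambda'$ lies in~$\gm^{d+1}$. Its valuation is therefore at least $(d+1)t/2$, which tends to $(d+1)/3$.
\end{proof}

We now come to the rigidity of the disc. By convention $\ord(0)=\infty$.

\begin{Prop}
\label{prop:disc}%
For each $0<t_1<2/3$ there is a constant $c(t_1)\geq2$ with the following property. Let $t\in[t_1,2/3)$ be irrational, let $\kappa\in\bbR$, and let $\Theta\in E_0$ be non-zero. Suppose that for every $\sigma\in\bbS$ there is $c_\sigma\in E_0$ with
\[
\nu_t(\sigma\Theta-c_\sigma\Theta)\geq\nu_t(\Theta)+\kappa .
\]
Then $\ord\big(b_t(\Theta)\big)\geq\kappa-c(t_1)$.
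\end{Prop}

\begin{proof}
Let $\Omega$ be a complete algebraically closed valued field containing~$W$, with value group~$\bbR$ and valuation ring~$\cO$. For $t\geq t_1$, choose $\varpi\in\Omega$ of valuation~$t$ and put $U=z/\varpi$. Let $R_t=\cO\langle U\rangle$ be the ring of analytic functions bounded by one on the disc $\ord(z)\geq t$. It contains~$E_0$ and~$R_{t_1}$, and its Gauss valuation extends~$\nu_t$.

\emph{Vector fields.} Choose an integer $M\geq3/t_1$ and an open subgroup $\bbS'\le\bbS$ such that $\sigma z\equiv z$ modulo $(2,z)^M$ for all $\sigma\in\bbS'$. For $t_1\le t<2/3$ we then have $\sigma U-U\in4R_t$. So $\sigma$ acts $\cO$-linearly on~$R_t$, in the form $\sigma=1+4\delta_\sigma$ with $\delta_\sigma(R_t)\subseteq R_t$. The series
\[
\xi_\sigma=\log\sigma=\sum_{j\geq1}(-1)^{j-1}\,\frac{4^j}{j}\,\delta_\sigma^{\,j}
\]
(here, the $2$-adic logarithm) converges to a continuous derivation of~$R_t$, and $\exp\xi_\sigma=\sigma$. We have $\xi_\sigma=\xi_\sigma(z)\,d/dz$, where the function $\xi_\sigma(z)$ is the restriction of the one obtained for $t=t_1$.

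We claim that the functions $\xi_\sigma(z)$, for $\sigma\in\bbS'$, have no common zero in the disc $\ord(z)\geq t_1$. A common zero~$z_0$ would be fixed by every $\sigma=\exp\xi_\sigma$. Each element of~$\bbS'$ would then lift to an automorphism of the specialization of~$F$ at~$z_0$. In characteristic zero, an endomorphism of a one-dimensional formal group is determined by its derivative, so these lifts commute. This is impossible, because $\bbS'$ is not abelian.

By the Nullstellensatz for Tate algebras, there are finitely many $\sigma_i\in\bbS'$, elements $\varphi_i\in R_{t_1}$ and an integer $c_0\geq0$ with $\sum_i\varphi_i\,\xi_{\sigma_i}(z)=2^{c_0}$. On every~$R_t$ this gives
\begin{equation}
\label{eq:span}%
2^{c_0}\,\frac{d}{dU}=\varpi\sum_i\varphi_i\,\xi_{\sigma_i}.
\end{equation}

\emph{Counting zeros.} Put $c(t_1)=c_0+2$ and $b=b_t(\Theta)$. We may assume that $\kappa>2$ and $b>0$. Rescale $\Theta$ by an element of~$\Omega$ so that $\nu_t(\Theta)=0$. By Weierstrass preparation, $\Theta$ generates the same ideal of~$R_t$ as a monic polynomial $\Theta_0\in\cO[U]$ of degree~$b$, and $R_t/(\Theta)$ is $\cO$-free on $1,U,\ldots,U^{b-1}$. Choose $\pi\in\cO$ of valuation $\kappa-2$ and consider the closed ideal $J=(\Theta,\pi)$.

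For $\sigma\in\bbS'$, the hypothesis says that $4\delta_\sigma\Theta\in(\Theta,4\pi)$. Since $R_t/(\Theta)$ is torsion-free, we get $\delta_\sigma\Theta\in J$. The identity
\[
\delta_\sigma(\varphi\,\Theta)=\sigma(\varphi)\,\delta_\sigma(\Theta)+\delta_\sigma(\varphi)\,\Theta
\]
shows that $\delta_\sigma$ preserves~$J$, and hence so does~$\xi_\sigma$. By~\eqref{eq:span}, the polynomial $2^{c_0}\,d\Theta_0/dU$ lies in~$J$. Its degree is less than~$b$, so all its coefficients are divisible by~$\pi$. The coefficient of $U^{b-1}$ is $2^{c_0}b$. Therefore $\ord(b)\geq\kappa-2-c_0$.
\end{proof}

\begin{Cor}
\label{cor:disc}%
Let $t\in[t_1,2/3)$ be irrational, let $\kappa\geq0$, and let $\lambda\in A$ be non-zero. Suppose that for every $\sigma\in\bbS$ we can write $\sigma\lambda=\alpha\lambda+\beta$ with $\alpha,\beta\in A$ and
\[
w(\beta)\geq w(\lambda)+\kappa
\]
for all three extensions~$w$ of~$\nu_t$. Then $\ord\big(b_t(\Nm\lambda)\big)\geq\kappa-c(t_1)$.
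\end{Cor}

\begin{proof}
The actions of $\bbS$ and $\GL_2(\bbF_2)$ commute, so
\[
\sigma\Nm\lambda=\prod_\gamma(\gamma\alpha\cdot\gamma\lambda+\gamma\beta).
\]
Fix one extension~$w$. Each $w\circ\gamma$ is again an extension, so $w(\gamma\beta)\geq w(\gamma\lambda)+\kappa$ for all~$\gamma$. Expanding the product gives $\nu_t(\sigma\Nm\lambda-\Nm\alpha\cdot\Nm\lambda)\geq\nu_t(\Nm\lambda)+\kappa$. Now apply Proposition~\ref{prop:disc}.
\end{proof}

\section{Constructing invariant pairs from free actions}
\label{sec:pairs}%

In this section $X$ is a finite free $A_4$-CW-complex with the integral cohomology ring of $S^n\times S^m$, where $1\le n<m$. The action on cohomology is trivial, since $A_4$ has no subgroup of index two. We put $Y=X/V$.

Write $\rmH^*(V,\bbF_2)=\bbF_2[s_1,s_2]$, and consider the invariants
\[
u=s_1^2+s_1s_2+s_2^2\qquad\textrm{and}\qquad v=s_1s_2(s_1+s_2).
\]
Define $p_1=u$ and $p_{j+1}=up_j^2+(\Sq^1p_j)^2$. Then $p_j$ lies in $\bbF_2[u,v]$, has degree $2^{j+1}-2$, and is congruent to $u^{2^j-1}$ modulo~$v$. We start from the following result.

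\begin{Thm}[{R\"uping--Stephan--Yal\c c\i n \cite[Thms.\,1.2 and~1.3]{RSY}}]
\label{thm:RSY}%
The kernel of $\rmH^*(A_4,\bbF_2)\to\rmH^*(X/A_4,\bbF_2)$ is generated by the two $k$-invariants of the action, which have degrees $n+1$ and~$m+1$. It is one of the following ideals:
\begin{enumerate}[\rm(a)]
\item
a \emph{fibered} ideal $\langle v^k,u^l\rangle$, with $1\le k\le2^{\ord(l)}$;
\item
a \emph{mixed} ideal $\langle v^ip_j^{2^q},\,p_{j+1}^{2^{q-1}}\rangle$, with $j,q\geq1$ and $0\le i<2^{q-1}$, where $i\geq1$ if $j=1$.
\end{enumerate}
\end{Thm}

In the mixed case the two degrees are $3i+2^q(2^{j+1}-2)$ and $2^q(2^{j+1}-1)$, so that $m-n=|2^q-3i|$.

\begin{Not}
\label{not:fg}%
For the rest of the section we assume that $k\geq2$ in the fibered case, which forces $l$ to be even, and that $q\geq2$ in the mixed case. Put $x=s_1^2$ and $y=s_2^2$. Then $v^2=L$ and $u^2=Q$, and $P_j=p_j^2$ is a form in $x,y$ of degree $2^{j+1}-2$. The two generators in Theorem~\ref{thm:RSY} can be written as
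\[
v^rf\qquad\textrm{and}\qquad g,
\]
with $r\in\{0,1\}$ and $f,g\in\bbF_2[x,y]$. Explicitly:
\begin{equation}
\label{eq:fg}%
\begin{array}{lll}
f=L^{\lfloor k/2\rfloor},\qquad & g=Q^{l/2}\qquad & \textrm{(fibered)},\\[3pt]
f=L^{\lfloor i/2\rfloor}P_j^{2^{q-1}},\qquad & g=P_{j+1}^{2^{q-2}}\qquad & \textrm{(mixed)}.
\end{array}
\end{equation}
The forms $f$ and $g$ are coprime and $C_3$-invariant, and $g$ is coprime to~$L$. Their degrees $d_f,d_g$ in $x,y$ are positive, and
\begin{equation}
\label{eq:degrees}%
\{n+1,m+1\}=\{2d_f+3r,\ 2d_g\}.
\end{equation}
The $k$-invariants restrict to the transgressions in the Serre spectral sequence of $X\to Y\to BV$, and they form a regular sequence in $\bbF_2[s_1,s_2]$. Hence
\[
\rmH^*(Y,\bbF_2)=\bbF_2[s_1,s_2]/(v^rf,\,g).
\]
\end{Not}

\begin{Lem}
\label{lem:torsion}%
The torsion subgroup of $\rmH^*(Y,\bbZ_{(2)})$ injects into $\rmH^*(Y,\bbF_2)$. Its image is spanned by the non-constant monomials in $x,y$ in even degrees, and by $v$ times the monomials in $x,y$ in odd degrees.
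\end{Lem}

\begin{proof}
The $\Sq^1$-homology of $\bbF_2[s_1,s_2]$ is one-dimensional. The regular sequence $v^rf,\,g$ consists of $\Sq^1$-cycles. Two long exact sequences then show that the $\Sq^1$-homology of $\rmH^*(Y,\bbF_2)$ has dimension at most four. As $\rmH^*(Y,\bbQ)=\rmH^*(X,\bbQ)$ has dimension four, the Bockstein spectral sequence degenerates at its second page. So the torsion has exponent two and maps isomorphically onto the image of~$\Sq^1$. To find that image, note that $\Sq^1$ is $\bbF_2[x,y]$-linear and sends the basis $1,s_1,s_2,s_1s_2$ to $0,x,y,v$.
\end{proof}

\begin{Not}
Let $\tau$ be the three-dimensional real representation of $A_4\le\SO(3)$, and let $BV^{-\tau}$ and $Y^{-\tau}$ be the Thom spectra of~$-\tau$. The inclusion $S^0\to S^\tau$ defines an \emph{Euler class}~$e$ in the degree-zero cohomology of~$BV^{-\tau}$, for any multiplicative theory. The representation~$\tau$ is oriented, and under the Thom isomorphism in ordinary cohomology $e$ becomes an integral lift of~$v$.

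We write $\MU$ for $2$-local complex cobordism. We also use the letters $x,y$ for the first Chern classes of the complexified characters $s_1,s_2$ of~$V$.
\end{Not}

\begin{Cons}
\label{cons:lambda}%
We construct classes $\lambda_f\in\MU^{2d_f}(BV)$ and $\lambda_g\in\MU^{2d_g}(BV)$ such that
\begin{equation}
\label{eq:vanish}%
e^r\lambda_f=0\ \textrm{ in }\MU^*(Y^{-r\tau})\qquad\textrm{and}\qquad\lambda_g=0\ \textrm{ in }\MU^*(Y).
\end{equation}
They will be polynomials in $x,y$ over~$\MU^*$, whose parts of lowest order in $x,y$ are integral lifts of $f$ and~$g$.

Start with any integral lift $\lambda$ of~$f$, and consider $e^r\lambda$ in the Atiyah--Hirzebruch spectral sequence of the finite spectrum~$Y^{-r\tau}$. It is a torsion class, because $x$ and $y$ are torsion in~$\MU^*(Y)$. Its term in filtration~$2d_f$ is a torsion class in integral cohomology with reduction $v^rf=0$. By Lemma~\ref{lem:torsion} this term vanishes.

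Suppose now that $e^r\lambda$ is non-zero, of filtration $s>2d_f$. Then $s$ is even, since $\MU^*$ is concentrated in even degrees. The spectral sequence degenerates rationally, so all boundaries in it are torsion. The leading term of $e^r\lambda$ is therefore represented by a torsion element of $\rmH^s(Y^{-r\tau},\bbZ_{(2)})\otimes\MU^*$. By Lemma~\ref{lem:torsion}, this element has the form $\sum c_{\alpha\beta}\,e^rx^\alpha y^\beta$, with $2\alpha+2\beta=s$ and $c_{\alpha\beta}\in\MU^*$. Subtracting $\sum c_{\alpha\beta}x^\alpha y^\beta$ from~$\lambda$ raises the filtration of~$e^r\lambda$. After finitely many steps we reach~$\lambda_f$.

The same procedure, with $g$ in place of~$f$ and $0$ in place of~$r$, produces~$\lambda_g$.
\end{Cons}

\begin{Not}
\label{not:E}%
Let $E$ be the Morava $E$-theory of~$F_0$. It is an even periodic $E_\infty$-ring with $\pi_0E=E_0$, on which $\bbS$ acts~\cite{GoerssHopkins04}. Choose a complex orientation $\MU\to E$, and use a unit of $\pi_2E$ to move even classes to degree zero. Then $E^*(BV)$ is concentrated in even degrees, and
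\[
\Lambda:=E^0(BV)=E_0[[x,y]]/([2]_F(x),[2]_F(y))
\]
represents the homomorphisms from the dual of~$V$ to~$F$; see~\cite[\S\,5]{HKR00}. The universal level structure gives a ring homomorphism $\Lambda\to A$, equivariant for $\bbS$ and for~$\Aut(V)$. The images of $\lambda_f$ and $\lambda_g$ in~$A$ keep their names. Their leading forms are $f$ and~$g$.
\end{Not}

\begin{Prop}
\label{prop:pair}%
The elements $\lambda_f,\lambda_g\in A$ form an invariant pair.
\end{Prop}

\begin{proof}
Only (IP\,1) remains to be checked. Consider the ideal
\[
K=\big\{\,\lambda\in\Lambda\ \big|\ e^r\lambda=0\textrm{ in }E^0(Y^{-r\tau})\,\big\}.
\]
It is stable under~$\bbS$. It is also stable under~$C_3$, because $X$ and $\tau$ are defined over~$A_4$. By~\eqref{eq:vanish} it contains $\lambda_f$ and~$\lambda_g$. It therefore suffices to show that the image of~$K$ in~$A$ lies in $(\lambda_f,\lambda_g)$.

Choose null-homotopies for~\eqref{eq:vanish}, that is, lifts of $e^r\lambda_f$ and $\lambda_g$ to the relative groups $\MU^*(BV^{-r\tau},Y^{-r\tau})$ and $\MU^*(BV,Y)$. Restricting them to the fiber~$X$ of $Y\to BV$ gives classes $t_f,t_g\in\widetilde{\MU}{}^*(X)$, of degrees $2d_f+3r-1$ and $2d_g-1$. Their reductions modulo~$2$ transgress to $v^rf$ and~$g$. Neither of these two elements is a multiple of the other, so both reductions are non-zero. It follows that $1,t_f,t_g,t_ft_g$ is a basis of $\MU^*(X)$ over~$\MU^*$, and hence gives a basis of $E^*(X)$ over~$E^*$.

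Now work with $E$-modules with $V$-action, that is, with functors from $BV$ to $E$-modules. Let $C_f$ and $C_g$ be the cofibers of
\[
e^r\lambda_f:\ S^{-r\tau}\wedge E\to E\qquad\textrm{and}\qquad\lambda_g:\ E\to E .
\]
The null-homotopies extend the unit $E\to E^{X_+}$ over $C_f$ and over~$C_g$. Multiplying the two extensions gives an equivariant map
\[
C_f\otimes_EC_g\longrightarrow E^{X_+},
\]
and this map is an equivalence by the previous paragraph.

Smash with $S^{r\tau}$ and take homotopy fixed points. The right-hand side then computes $E^*(Y^{-r\tau})$. Put $M=E^0(BV^{-r\tau})$. Since $E^*(BV)$ is even, we have $\pi_0(S^{r\tau}\wedge C_f)^{hV}=M/e^r\lambda_f\Lambda$. The long exact sequence for multiplication by~$\lambda_g$ now shows that the kernel of $M\to E^0(Y^{-r\tau})$ is $e^r\lambda_f\Lambda+\lambda_gM$. So every $\lambda\in K$ satisfies
\begin{equation}
\label{eq:kernel}%
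e^r\lambda\in e^r\lambda_f\Lambda+\lambda_gM .
\end{equation}
For $r=0$ this is the claim.

For $r=1$, multiply~\eqref{eq:kernel} by~$e$. The representation $2\tau$ is complex, so there is a Thom isomorphism $E^0(BV^{-2\tau})\simeq\Lambda$. It takes $e^2$ to the top Chern class of the complexification of~$\tau$, which is~$\hat L$. Thus $\hat L(\lambda-\alpha\lambda_f)\in\lambda_gA$ for some $\alpha\in A$. The ring~$A$ is factorial, and $\hat L$ is coprime to~$\lambda_g$ because $L$ is coprime to~$g$. Hence $\lambda\in(\lambda_f,\lambda_g)$.
\end{proof}

\section{The results}
\label{sec:results}%

We first bound the degrees of an arbitrary invariant pair, and then return to group actions. Put $c=c(1/3)$, in the notation of Proposition~\ref{prop:disc}.

\begin{Thm}
\label{thm:pairs}%
There is a constant $C_0$, and for each $0<\eps<1$ a constant $c_\eps$, with the following property. Let $\lambda_1,\lambda_2$ be an invariant pair whose leading forms have degrees $d_1\le d_2$. Write the leading form of~$\lambda_1$ as $L^ah'$, with $h'$ coprime to~$L$ and of degree~$d'$.
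\begin{enumerate}[\rm(a)]
\item
If $d'>0$, then $d_2-d_1\le3\ord(d')+3c$.
\item
If $d'=0$, then either $d_2-d_1\le C_0\log d_2$, or $\ord(d_2)\geq(1-\eps)a-c_\eps$ for all~$\eps$.
\end{enumerate}
\end{Thm}

\begin{proof}
Let $I=(\lambda_1,\lambda_2)$. Throughout, $t$ is irrational and $w$ runs through the extensions of~$\nu_t$. For every $\sigma\in\bbS$ we have
\begin{equation}
\label{eq:first}%
\sigma\lambda_1\in A\lambda_1+A\lambda_2 .
\end{equation}

(a) We may assume $d_2>d_1$. Take $t$ close to~$2/3$. By Lemma~\ref{lem:ends},
\[
w(\lambda_1)=a+d't/2,\qquad w(\lambda_2)\geq d_2t/2,\qquad b_t(\Nm\lambda_1)=3d' .
\]
By~\eqref{eq:first}, Corollary~\ref{cor:disc} applies to~$\lambda_1$ with $\kappa=(d_2-d')t/2-a$. As $t\to2/3$, this number tends to $(d_2-d_1)/3$. Hence $\ord(d')\geq(d_2-d_1)/3-c$.

\smallbreak

(b) Now $d_1=3a$ with $a\geq1$, and the leading form of~$\lambda_2$ is coprime to~$L$. By Lemma~\ref{lem:ends}, for all $0<t<2/3$,
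\begin{equation}
\label{eq:lambda2}%
w(\lambda_2)=d_2t/2\qquad\textrm{and}\qquad b_t(\Nm\lambda_2)=3d_2 .
\end{equation}
Put $\phi(t)=\nu_t(\Nm\lambda_1)/6$, the average of the three numbers $w(\lambda_1)$. This is a non-decreasing function, equal to~$a$ just below~$2/3$. So $\phi(t)\le a$ for $t<2/3$, and $b_t(\Nm\lambda_1)\le6a/t$ by~\eqref{eq:slope}.

Fix $0<t_1<2/3$. Call $t\in[t_1,2/3)$ \emph{admissible} if
\begin{equation}
\label{eq:adm}%
d_2t/2>a+\log(6a/t_1)+c(t_1).
\end{equation}

\emph{Step 1: if $t$ is admissible, then $w(\lambda_1)=a$ for all~$w$.} Since $I$ is $C_3$-stable and $C_3$ is transitive on the extensions, the number $\min(w(\lambda_1),w(\lambda_2))$ does not depend on~$w$. For at least one~$w$ we have $w(\lambda_1)\le\phi(t)\le a<d_2t/2$. By~\eqref{eq:lambda2}, the minimum is then attained at~$\lambda_1$ for every~$w$. So $w(\lambda_1)=\phi(t)$ for every~$w$.

By~\eqref{eq:first}, Corollary~\ref{cor:disc} applies to~$\lambda_1$ with $\kappa=d_2t/2-a$. Together with~\eqref{eq:adm} it gives
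\[
\ord\big(b_t(\Nm\lambda_1)\big)>\log(6a/t_1).
\]
As $0\le b_t(\Nm\lambda_1)\le6a/t_1$, this forces $b_t(\Nm\lambda_1)=0$. The slope of~$\phi$ is non-negative and non-increasing, so $\phi$ is constant on $[t,2/3)$. Thus $\phi(t)=a$.

\emph{Step 2: if $t$ is admissible, then}
\begin{equation}
\label{eq:key}%
\ord(d_2)\geq a\,(1-3t/2)-c(t_1).
\end{equation}
Let $\sigma\in\bbS$. The element $\sigma\lambda_2$ lies in $I\cap\gm^{d_2}$. Write it as $\beta\lambda_1+\alpha\lambda_2$. We can arrange that $\beta\in\gm^{d_2-d_1}$, as follows. If $\beta\notin\gm^{d_2-d_1}$, then $\beta\lambda_1$ has order less than~$d_2$. This is impossible, since $\beta\lambda_1=\sigma\lambda_2-\alpha\lambda_2$ lies in~$\gm^{d_2}$ and the graded ring of~$A$ is a domain. So the condition holds automatically.

By Step~1 and Lemma~\ref{lem:ends}\,(b),
\[
w(\beta\lambda_1)\geq(d_2-3a)t/2+a=w(\lambda_2)+a(1-3t/2).
\]
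Corollary~\ref{cor:disc} for~$\lambda_2$, combined with~\eqref{eq:lambda2}, gives~\eqref{eq:key}.

\emph{Step 3: a first exponential bound.} Take $t_1=1/3$ and put $\theta=a+\log(18a)+c$. The ratio $\theta/a$ is bounded by an absolute constant. An irrational $t\in(1/3,2/3)$ is admissible exactly when $t>2\theta/d_2$.

Suppose first that $d_2<6\theta$. If also $d_2>3\theta$, let $t$ decrease to $2\theta/d_2$ in~\eqref{eq:key}. This gives
\[
\log d_2+c\ \geq\ \frac{a\,(d_2-3\theta)}{d_2}\ \geq\ \frac{a}{6\theta}\,(d_2-3\theta).
\]
So, whether or not $d_2>3\theta$, the number $d_2-3\theta$ is at most a constant multiple of $\log d_2$. The same is true of $3\theta-d_1=3\log(18a)+3c$, since $d_2\geq3a\geq3$. This is the first alternative in~(b).

Suppose next that $d_2\geq6\theta$. Let $t$ decrease to $1/3$ in~\eqref{eq:key}. We get $\ord(d_2)\geq a/2-c$, and in particular $d_2\geq2^{a/2-c}$.

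\emph{Step 4: the sharp rate.} Stay in the last case, and take $t_1=\eps/2$. As $d_2\geq2^{a/2-c}$, inequality~\eqref{eq:adm} holds for every $t\geq t_1$ once $a$ exceeds a bound depending only on~$\eps$. For such~$a$, formula~\eqref{eq:key} with $t$ close to~$t_1$ gives $\ord(d_2)\geq(1-\eps)a-c(t_1)$. The remaining values of~$a$ are absorbed by enlarging the constant.
\end{proof}

\begin{Thm}
\label{thm:main}%
There are constants $C$, $C'$ and $C_\eps$ as follows. Let $X$ be a finite free $A_4$-CW-complex with the integral cohomology ring of $S^n\times S^m$, where $1\le n<m$.
\begin{enumerate}[\rm(a)]
\item
If the ideal of~$X$ is the mixed ideal with parameters $(i,j,q)$, then
\[
m-n=|2^q-3i|\le6q+C'\qquad\textrm{and}\qquad m-n\le C\log m .
\]
\item
If the ideal of~$X$ is $\langle v^k,u^l\rangle$, then either $m-n\le C\log m$, or $n=3k-1$, $m=2l-1$ and $k\le(2+\eps)\ord(l)+C_\eps$ for every $\eps>0$.
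\end{enumerate}
\end{Thm}

\begin{proof}
The cases set aside in Notation~\ref{not:fg} are immediate. If $q=1$, then $m-n=2$. If $k=1$, then $\{n,m\}=\{2,2l-1\}$, and the statement holds as soon as $C$ and $C_\eps$ are at least~$1$.

In all other cases, Proposition~\ref{prop:pair} provides an invariant pair with the leading forms $f,g$ of~\eqref{eq:fg}. By~\eqref{eq:degrees},
\[
m-n\le2\,|d_f-d_g|+3 .
\]

In the mixed case, the parts of $f$ and $g$ coprime to~$L$ have degrees $2^q(2^j-1)$ and $2^{q-1}(2^{j+1}-1)$. Both are positive and have $\ord$ at most~$q$. Theorem~\ref{thm:pairs}\,(a) gives $|d_f-d_g|\le3q+3c$. Since $2^q\le m$, this proves~(a).

In the fibered case, $d_g=l$ and $f=L^a$ with $a=\lfloor k/2\rfloor$. If $d_g\le d_f$, then Theorem~\ref{thm:pairs}\,(a) gives $d_f-d_g\le3\ord(l)+3c$, which is the first alternative. If $d_f<d_g$, apply Theorem~\ref{thm:pairs}\,(b). Either we are again in the first alternative, or
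\[
\ord(l)\geq(1-\eps)(k-1)/2-c_\eps
\]
for all $0<\eps<1$. After renaming~$\eps$, this is the stated bound on~$k$. Finally, we may assume $m-n>3$. Then $d_f<d_g$ and~\eqref{eq:degrees} force $n+1=3k$ and $m+1=2l$.
\end{proof}

We turn to existence. The manifolds below are close relatives of those built from Clifford systems by Ferus, Karcher and M\"unzner~\cite{FKM81}.

\begin{Cons}
\label{cons:X}%
Let $k\le\rho(l)$. By the Hurwitz--Radon theorem, there is a linear map $\mathbf p\mapsto\mu_{\mathbf p}$ from $\bbR^k$ to the real $l\times l$ matrices such that $\mu_{\mathbf p}^{T}\mu_{\mathbf p}=|\mathbf p|^2\,\mathrm{Id}$. We choose it as the restriction of such a map on~$\bbR^{\rho(l)}$. Define
\[
X(k,l)=\Big\{\,(\mathbf p,\mathbf q)\in S(\bbR^3\otimes\bbR^k)\times S(\bbR^3\otimes\bbR^l)\ \Big|\ \sum_{i=1}^3\mu_{\mathbf p_i}^{T}\,\mathbf q_i=0\,\Big\}.
\]
The group $\SO(3)$ acts through the factors~$\bbR^3$. The equation is invariant, since it is obtained by contracting these two factors with the inner product.
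\end{Cons}

\begin{Thm}
\label{thm:exist}%
The action of $\SO(3)$ on $X(k,l)$ is free. If $k\neq l$, then $X(k,l)$ is diffeomorphic to $S^{3k-1}\times S^{2l-1}$.
\end{Thm}

\begin{proof}
Suppose that a non-trivial rotation, with axis spanned by the unit vector~$\mathbf a$, fixes $(\mathbf p,\mathbf q)$. Then $\mathbf p=\mathbf a\otimes\mathbf p'$ and $\mathbf q=\mathbf a\otimes\mathbf q'$ for unit vectors $\mathbf p',\mathbf q'$. The equation becomes $\mu_{\mathbf p'}^{T}\mathbf q'=0$, which is impossible. So the action is free.

For each $\mathbf p\in S^{3k-1}$, the map $(\mu_{\mathbf p_1},\mu_{\mathbf p_2},\mu_{\mathbf p_3}):\bbR^l\to\bbR^{3l}$ is an isometric embedding. The orthogonal complements of the images form a stably trivial vector bundle of rank~$2l$ over~$S^{3k-1}$, and $X(k,l)$ is its unit sphere bundle. We claim that this bundle is trivial when $k\neq l$.

If $k<\rho(l)$, it is the restriction of the bundle over $S^{3\rho(l)-1}$ to a proper subsphere. That subsphere is contractible in the big sphere, so the restriction is trivial. If $k=\rho(l)\neq l$, then $l\notin\{1,2,4,8\}$, and therefore $3\rho(l)\le2l$. The rank then exceeds the dimension of the base, so stable triviality implies triviality.
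\end{proof}

Theorems~\ref{thm:RSY}, \ref{thm:main} and~\ref{thm:exist} together prove Theorem~\ref{thm:intro}. They also settle the growth of the second dimension:

\begin{Cor}
\label{cor:rate}%
Let $G$ be $A_4$, $S_4$ or~$A_5$. For $n\equiv2\pmod3$, let $m_G(n)$ be the least $m\geq2n$ such that $G$ acts freely on a finite CW-complex homotopy equivalent to $S^n\times S^m$. Then
\[
\lim_{n\to\infty}\frac{\log m_G(n)}{n}=\frac16 .
\]
The same limit is obtained if one only allows smooth actions on $S^n\times S^m$.
\end{Cor}

\begin{proof}
Write $n=3k-1$. We have $A_4\le G\le\SO(3)$. For large~$k$, Theorem~\ref{thm:exist} with $l=2^{\lceil k/2\rceil}$ gives a smooth free action with $2n\le m<2^{k/2+2}$.

Conversely, if $m\geq2n$ and $n$ is large, then $m-n\geq m/2>C\log m$. So alternative~(b) of Theorem~\ref{thm:intro} holds, and $\log m\geq\ord(l)\geq(k-C_\eps)/(2+\eps)$ for every~$\eps>0$.
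\end{proof}

\begin{Rem}
\label{rem:window}%
Both realization questions of~\cite{RSY} have negative answers.

For the fibered family, take $l=3\cdot2^s$ with $s$ large. Then $\langle v^k,u^l\rangle$ is Steenrod closed for all $k\le2^s$, and $m-n\geq l$ for these~$k$. By Theorem~\ref{thm:main}\,(b), only values $k\le(2+o(1))s$ can be realized. By Theorem~\ref{thm:exist}, all values $k\le2s$ are realized, as Theorem~\ref{thm:RSY} and the degrees identify the ideal.

For the mixed family, fix $j$ and~$q$. By Theorem~\ref{thm:main}\,(a), at most $4q+O(1)$ of the roughly $2^{q-1}$ values of~$i$ can be realized.

Consider finally the pairs with $m-n\le C\log m$ and $m\le N$. The mixed ideals contribute $O(\log^3N)$ candidates, by the bound just stated. For a fibered ideal with $m$ large, the conditions $k\le2^{\ord(l)}$ and $|3k-2l|\le C\log m$ force $l$ to be a power of two, which leaves $O(\log^2N)$ candidates. We do not know whether infinitely many of these pairs occur.
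\end{Rem}

\end{document}
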